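\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathcal A}\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}\newcommand{\e}{\varepsilon}
\newcommand{\Hdg}{\operatorname{Hdg}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dv}{\operatorname{div}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\hd}[1]{\bigskip\centerline{\bf #1}\medskip}
\newcommand{\p}[1]{\medskip{\bf #1}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf HODGE CLASSES AND SPECIAL LAGRANGIAN BRANES}
\smallskip
\centerline{\bf ON MIRROR TORI}

\hd{0. Introduction}

\p{0.1. Plan of the paper.} In [Ma], Yu.~I.~Manin defined mirror duality for quotients $\A=T/B$ of algebraic tori by period lattices, over a complete normed field $K$ which may be complex or $p$--adic. Our subject is the image of the Hodge conjecture under this duality.

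In the first section, we view the periods of $\A$ as a class $\beta\in H^2(X,K^*)$, the $B$--field, on the real torus $X$ underlying the mirror. The Hodge classes which persist up to the cusp become homology classes of $X$ of middle dimension. By a {\it brane} we mean a closed immersed special Lagrangian submanifold of $X$ on which $\beta$ is trivial. Theorem 1.3.2 says that, in every dimension $n\ge3$ and for a suitable flat metric, {\it the Hodge classes are exactly the rational combinations of classes of branes.} This includes the Weil classes of split type for all CM fields. The torus $\A$ need not be algebraic. Applying the theorem to Voisin's tori, we obtain {\it branes whose classes are mirror to no complex of coherent sheaves} (Corollary 1.3.3).

In the second section, we prove the underlying existence statement, Theorem 1.3.1. On $\C^n/\Gamma$, with an arbitrary lattice $\Gamma$, every rational class interior to the cone spanned by special Lagrangian planes has a multiple represented by a connected immersed special Lagrangian. Moreover, every class of degree two which annihilates the given class can be made to vanish on it. The Appendix collects the facts about Lawlor necks that we use.

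We first place these results among the known ones.

\p{0.2. On the Hodge conjecture.} For abelian varieties, the Hodge conjecture is known in dimension at most five, by the work of Markman [Mar], and in the CM case (see the report [Mi]). The standard test in families is given by Weil classes. For a general imaginary quadratic field they are known to be algebraic on fourfolds and on split sixfolds [Mar]. Kontsevich suggested looking for a counterexample at the cusp, by tropical methods [Zh].

Katzarkov proposed to construct algebraic cycles as mirrors of Lagrangians. The preprint [OA] attempted this for split eightfolds, starting from a graded immersion supplied by the Gromov--Lees theorem. It was withdrawn. Lekili and Sheridan [LS] explain that the immersions obtained in this way are typically obstructed in the sense of Floer theory.

Special Lagrangians are the objects which [StYZ] and [TY] match with stable objects on the complex side. They minimize volume and are real analytic, so one could expect their existence to be as delicate as that of algebraic cycles. We show that they exist in all Hodge classes, up to multiples and differences, and that this happens even where the corresponding sheaves do not exist. The second fact shows that the unobstructedness hypothesis in Joyce's form of the correspondence [Jo2] cannot be dropped, even at the level of homology classes.

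We do {\it not} prove the Hodge conjecture. Our branes are only immersed, and we do not know whether they can be chosen unobstructed when $\A$ is algebraic.

\p{0.3. Special Lagrangian cycles.} The question whether a class on a flat torus has a multiple represented by a calibrated integral cycle goes back to Lawson [La], who related it to the Hodge conjecture. The variational approach to Lagrangian classes is due to Schoen and Wolfson [SW]. The closest constructions to ours are the connected sums of Butscher [Bu], Y.-I.~Lee [Le1], D.~Lee [Le2] and Joyce [Jo1], which join given closed special Lagrangians by Lawlor necks. Here nothing is given to start with: flat subtori on which the $B$--field is trivial do not produce Weil classes (see 1.1.3).

We first construct closed Lagrangians whose phase is only close to a constant. This uses Gromov's $h$--principle and Po\'enaru's pleating (see [Gr]), and the laminates of convex integration. The idea of prescribing the Gauss measure of a cycle is that of Burago and Ivanov [BI]. The branched model $\operatorname{Re}z^{3/2}$ is familiar from [Do] and [He]. These Lagrangians have uncontrolled size. We make them special by inserting necks along the edges of an expander graph. The linearized equation then has a right inverse whose norm is independent of the size. The bounded flows responsible for this play a similar role in [BW].

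\hd{1. Hodge classes and branes for complex and $p$--adic tori}

\p{1.1. Periods as a $B$--field.} Let $K$ be a complete normed field, and $H,B$ free abelian groups of rank $n\ge3$. As in [Ma], 1.1.2, a torus $\A=T/B$ with character group $H$ is given by a pairing $q:H\times B\to K^*$. We assume that $\log|q|$ is non--degenerate. Put
$$
\Gamma=H\oplus B,\qquad V=\Gamma_\R,\qquad X=V/\Gamma .
$$
For $K=\C$ this is the real torus underlying the mirror partners of $\A$: see [Ma], (1.5). We identify $H_k(X,\Z)$ with $\wedge^k\Gamma$, and real cohomology classes with constant forms.

Let $\beta\in H^2(X,K^*)$ be the alternating pairing which is trivial on $H$ and on $B$ and satisfies $\beta(b,h)=q(h,b)$. The form $\omega=-\log|\beta|$ is symplectic. Let $U\subset H^2(X,\Q)$ be the space of all $\lambda\circ\beta$ with $\lambda\in\Hom(K^*,\Q)$. The values of $\beta$ generate a finitely generated group, so $\omega\in U_\R$.

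\p{1.1.1. Hodge classes.} Put
$$
\Hdg(\A)=\{v\in H_n(X,\Q)\ |\ u\cap v=0\ \text{ for all } u\in U\}.
$$
To explain the name, write $B^t=\Hom(B,\Z)$. For $\tau\in U_\C$ with non--degenerate imaginary part, let $\A_\tau$ be the complex torus with periods $e^{2\pi i\tau(b,h)}$. Then $H^1(\A_\tau,\Z)=H\oplus B^t$, and $H^{1,0}$ is spanned by the vectors $h+\tau(\cdot,h)$. An orientation of $B$ gives
$$
H_n(X,\Z)=\bigoplus_p\wedge^pH\otimes\wedge^{n-p}B
\cong\bigoplus_p\wedge^pH\otimes\wedge^pB^t\subset H^{*}(\A_\tau,\Z).
\eqno(1.1)
$$

\p{1.1.2. Proposition.} {\it Under (1.1), $\Hdg(\A)$ is the space of rational classes which are Hodge on all $\A_\tau$.}

{\bf Proof.} Let $N_\tau$ be the derivation of the cohomology ring which sends $h$ to $\tau(\cdot,h)$ and kills $B^t$. Under (1.1) it is the cap product with $\tau$, up to signs. Let $F^p$ be spanned by the monomials of degree at least $p$ in $H$. A rational class $c$ of degree $2p$ is Hodge on $\A_\tau$ if and only if $e^{-N_\tau}c\in F^p$. This holds for $c\in\Hdg(\A)$.

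Conversely, if it holds on an open subset of $U_\C$, then $N_\tau^kc\in F^p$ for all $\tau\in U_\C$ and $k\ge0$. Let $c_a$ be the component of $c$ of degree $a$ in $H$. Taking $k=0,1$ we get $c_a=0$ for $a<p$ and $N_\tau c_p=0$. For $a>p$ we get $N_\omega^{2(a-p)}c_a=0$. Since $\omega$ identifies $H_\R$ with $B^t_\R$, the representation theory of $sl_2$ gives $c_a=0$.

\p{1.1.3. Example.} Let $F$ be a CM field, $B$ a lattice in $F^m$, $m\ge2$, and $H=B$. Choose a basis $u_j$ of the space of traces of Hermitian forms, consisting of forms which are integral and positive definite. Put $q=\prod q_j^{u_j}$, where the $q_j\in K^*$ are multiplicatively independent and $|q_j|<1$. Then the $\A_\tau$ with $\im\tau>0$ form the complete family of abelian varieties of split Weil type of dimension $m[F:\Q]$. Hence $\Hdg(\A)$ contains the Weil classes $\wedge_F^{2m}H^1$.

A Lagrangian subspace of $\Gamma_\Q$ on which $U$ vanishes is stable under all Hermitian matrices, hence under the algebra $M_m(F)$ that they generate. Its class is therefore fixed by all $z\in F$ with $z\bar z=1$. No non--zero Weil class has this property.

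\p{1.2. Flat Calabi--Yau structures.} Such a structure on $(X,\omega)$ is a linear identification of $(V,\omega)$ with $(\C^n,\sum dx_j\wedge dy_j)$. Put $\Omega=dz_1\wedge\dots\wedge dz_n$.

Let $\Pi\subset\wedge^nV$ be the kernel of the contraction with $\omega$. We regard the connected manifold $\G$ of oriented Lagrangian planes as a set of unit vectors in $\Pi$. It spans $\Pi$, and by analyticity so does each of its non--empty open subsets. The {\it phase} of $P\in\G$ is defined by $\Omega(P)=e^{i\theta(P)}$. The planes of phase $\vartheta$ form an orbit $\G(\vartheta)$ of $SU(n)$. An immersion is {\it special Lagrangian} if all its tangent planes lie in one $\G(\vartheta)$: see [HL].

Let $C_\vartheta$ be the convex cone generated by $\G(\vartheta)$. We call a vector {\it positive} if it lies in the relative interior of some $C_\vartheta$.

\p{1.2.1. Segments and boxes.} If $e_j$ is an oriented orthonormal basis of $P\in\G$, the planes near $P$ are represented by the vectors
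$$
\xi(S)=(e_1+iSe_1)\wedge\dots\wedge(e_n+iSe_n),
$$
with $S$ real symmetric. The coordinates of $\xi(S)$ are the minors of $S$. If $S_1-S_0$ has rank one, then $\xi_s=\xi((1-s)S_0+sS_1)$ is affine in $s$. We call such a family a {\it segment}. Choose a basis of symmetric matrices consisting of matrices of rank one. A {\it box} is a product of intervals in the resulting coordinates. Any two points of a box are joined by a chain of segments.

\p{1.2.2. Lemma.} {\it a) Positive vectors form an open cone in $\Pi$.

b) Every non--zero real vector of type $(n,0)+(0,n)$ is positive.

c) Let $P_\alpha=e^{i\alpha}\R^n\in\G$. Then $P_\alpha-P_{-\alpha}$ is positive for small $\alpha>0$.}

{\bf Proof.} a) Let a linear form $l$ vanish on $\G(0)$. The linear span of a segment is a real plane consisting of Lagrangian vectors, and $\Omega$ maps it isomorphically to $\C$. Hence $l$ is proportional to $\im\Omega$ on it. Thus $l/\im\Omega$ is constant on a small box, and $l$ is proportional to $\im\Omega$ on $\Pi$. This shows that $C_0$ spans the hyperplane $\im\Omega=0$. A vector close to an interior point of $C_0$ can be moved into this hyperplane by a small scalar rotation of $\C^n$. The assertion follows.

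b) The barycenter of the invariant measure on $\G(\vartheta)$ is interior to $C_\vartheta$. It is $SU(n)$--invariant and lies in $\Pi$, so it has type $(n,0)+(0,n)$. As $\vartheta$ varies we get all rays of this type.

c) The function $\alpha\mapsto P_\alpha$ is a trigonometric polynomial of degree $n$. The interpolation formula of M.~Riesz gives
$$
\frac{dP_\alpha}{d\alpha}\Big|_{\alpha=0}=\frac1{4n}\sum_{k=1}^{2n}\frac{Q_k}{\sin^2(\alpha_k/2)},\qquad
\alpha_k=\frac{(2k-1)\pi}{2n},\quad Q_k=(-1)^{k-1}P_{\alpha_k}.
$$
All $Q_k$ have phase $\pi/2$. Summing geometric series, we see that $\sum Q_k$ has type $(n,0)+(0,n)$. By b), the derivative is positive, and a) finishes the proof.

\p{1.3. Branes.} A {\it brane} is a special Lagrangian immersion $f:L\to X$ of a closed connected oriented manifold, such that $f^*\beta$ is trivial in $H^2(L,K^*)$. The following theorem will be proved in Section 2.

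\p{1.3.1. Theorem.} {\it Let $n\ge3$, let $\Gamma\subset\C^n$ be any lattice, and $X=\C^n/\Gamma$. Let $v\in H_n(X,\Q)$ be positive. Then there are a closed connected oriented manifold $L$ and a real analytic special Lagrangian immersion $f:L\to X$ such that:

a) $f_*[L]=Nv$ for some integer $N>0$;

b) $f^*u=0$ for every $u\in H^2(X,\R)$ with $u\cap v=0$.}

A {\it polarization} of $\A$ is a homomorphism $\phi:B\to H$ such that $q(\phi b,b')$ is symmetric and $-\log|q(\phi b,b)|$ is positive definite. It defines a complex structure $J$ on $V$, compatible with $\omega$, by $Jb=\phi b$.

\p{1.3.2. Theorem.} {\it For every torus $\A$ as in 1.1, there is a flat Calabi--Yau structure on $(X,\omega)$ with the following property. A class $v\in H_n(X,\Q)$ lies in $\Hdg(\A)$ if and only if
$$
Nv=[L_1]-[L_2]
$$
for two branes $L_1,L_2$ and some integer $N>0$. If $\A$ is polarized, one can take the complex structure defined by the polarization.}

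{\bf Proof.} For a brane and $u\in U$ we have $f^*u=0$, hence $u\cap f_*[L]=0$. This proves one implication.

For the other, we first find a positive class $v_0\in\Hdg(\A)$. The symplectic group acts transitively on pairs of transversal Lagrangian planes. So we can choose the structure in such a way that $H_\R$ and $B_\R$ become the planes $P_{\pm\alpha}$ of Lemma 1.2.2 c). Their classes lie in $\Hdg(\A)$, and by openness some rational combination of them is positive. In the polarized case, $J$ preserves $\Gamma_\Q$ and $U$ consists of $(1,1)$--forms. We can then take for $v_0$ any non--zero rational vector of type $(n,0)+(0,n)$.

Now write $v=(v+kv_0)-kv_0$. For large $k$ both terms are positive, and Theorem 1.3.1 represents multiples of them by immersions $f$ with $f^*U=0$. The class $f^*\beta$ is then of finite order. Composing $f$ with multiplication by an integer $m$ on $X$ preserves the special Lagrangian condition, replaces $f^*\beta$ by its $m^2$--th power, and multiplies $f_*[L]$ by $m^n$. For suitable $m$ we get branes. Their fundamental groups surject onto $\Z$, since their classes in $X$ are non--zero. Passing to connected cyclic coverings, we can make the two multiples equal.

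\p{1.3.3. Corollary.} {\it There is a complex torus $\A=T/B$ of dimension four whose mirror carries a brane $L$ such that $[L]$, viewed in $H^*(\A,\Q)$ by (1.1), is not a rational combination of Chern characters of coherent sheaves.}

{\bf Proof.} Let $H$ and $B^t$ be free $\Z[i]$--modules of rank two, and let $\tau$ range over $\Hom_{\Z[i]}(H,B^t)\otimes\C$. The $\A_\tau$ form an open part of the family of all four--dimensional complex tori of Weil type for $\Z[i]$. Let $\A$ be a very general member. Voisin proved in [Vo] that $\A$ has no Hodge classes of degree two, and that every coherent sheaf on it has $c_2=0$. On the other hand, $\Hdg(\A)$ contains non--zero Weil classes of degree four. Apply Theorem 1.3.2 to one of them. One of the two branes has a non--zero component in $H^4(\A,\Q)$.

\p{1.3.4. Remarks.} If $K$ is a finite extension of $\Q_p$, then $\omega$ is proportional to a rational form, and $X$ has many flat Lagrangian subtori. The content of Theorem 1.3.2 then lies in the condition on $\beta$, which involves the units among the periods.

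Our proof gives no bound for $N$, and it says nothing about the boundary of $C_\vartheta$. For even $n\ge4$ this boundary contains the positive combinations of holomorphic Lagrangian planes of a flat hyperk\"ahler structure. A special Lagrangian in such a class is a complex subvariety, by Wirtinger's inequality.

\hd{2. Construction of special Lagrangian branes}

\p{2.1. Pairs.} Let $X$ and $v$ be as in Theorem 1.3.1. After a rotation, $v$ is interior to $C_0$. From now on $U\subset H^2(X,\Q)$ denotes the annihilator of $v$. Since $v$ is rational, its real annihilator is $U_\R$, and it contains $\omega$. For small $\e>0$, let $\G_\e\subset\G$ be the connected open set $|\theta|<\e$.

An {\it $\e$--piece} is a compact oriented $n$--manifold, possibly with boundary, immersed in $X$ with tangent planes in $\G_\e$. We always extend it slightly beyond its boundary. An {\it $\e$--pair} consists of two $\e$--pieces $A_+,A_-$ and an identification of neighborhoods of their boundaries. This identification must respect the immersions, the orientations and the inner sides. We also require that every $u\in U$ have primitives on $A_+$ and $A_-$ which agree near the boundary. Equivalently, $U$ vanishes in the real cohomology of the closed manifold $A_+\cup(-A_-)$. The class of this manifold in $H_n(X,\Z)$ is called the class of the pair.

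\p{2.1.1. Proposition.} {\it Some positive multiple of $v$ is the class of an $\e$--pair.}

{\bf Proof.} Choose an integral basis $u_1,\dots,u_k$ of $U$. Let $Y\to X$ be a principal $(S^1)^k$--bundle with connection forms $\lambda_j$ such that $d\lambda_j=u_j$. Let $\lambda$ be the combination of the $\lambda_j$ with $d\lambda=\omega$.

The cohomology of the nilmanifold $Y$ is computed by $\wedge V^*\otimes\wedge(\lambda_1,\dots,\lambda_k)$. Hence the kernel of $H^n(X,\Q)\to H^n(Y,\Q)$ is $U\wedge H^{n-2}(X,\Q)$. It vanishes on $v$, so $v$ lifts to $H_n(Y,\Q)$. By the theorems of Serre and Pontryagin--Thom, a multiple of the lift is represented by a map $g:M\to Y$, where $M$ is closed, connected and stably parallelizable. Such a manifold is parallelizable if its Euler characteristic ($n$ even) or its mod 2 semicharacteristic ($n$ odd) vanishes [BK]. We arrange this by connected sums with $S^1\times S^{n-1}$ and $S^2\times S^{n-2}$.

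Call a map of an open subset of $M$ to $Y$ a {\it solution} if it pulls $\lambda$ back to zero and projects to an immersion with tangent planes in $\G_\e$. Locally $(Y,\lambda)$ is the product of a contact manifold and $\R^{k-1}$. So this relation is locally integrable and microflexible, as is that of Legendrian immersions. It is invariant under isotopies of $M$. By Gromov's theorem ([Gr], 2.2.2; [EM], Ch.~13), on an open manifold the solutions of such a relation form a space weakly equivalent to that of formal solutions.

A parallelization of $M$ makes $g$ into a formal solution: map each tangent space to the horizontal lift of $\R^n$. Take an open ball in $M$. We get a solution $g_0$ on the complement of its center, and a solution $g_1$ on the ball. On a shell $S^{n-1}\times(-1,1)$ they are joined by a path of solutions $g_t$. We choose it in the homotopy class of the obvious path of formal solutions. Then the map $M\to Y$ assembled from $g_0$, the path, and $g_1$ is homotopic to $g$.

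Project everything to $X$. Let the coordinate $r\in(-1,1)$ increase towards the center, and let $Z=S^{n-1}\times[-\frac12,\frac12]$. Choose a fine subdivision $0=t_0<\dots<t_m=1$. Up to a reparametrization close to the identity, $g_{t_{j+1}}$ is the graph of a small closed 1--form in a Weinstein neighborhood of $g_{t_j}$. This form is exact because $n\ge3$. Cutting off its primitive and the reparametrization, we get an $\e$--piece $Z\to X$ equal to $g_{t_j}$ near $r=-\frac12$ and to $g_{t_{j+1}}$ near $r=\frac12$.

Let $A_+$ consist of these $m$ pieces, of $g_0$ on the part of $M$ outside the sphere $r=\frac12$, and of $g_1$ on the part inside $r=-\frac12$. Let $A_-$ consist of the pieces $(Z,g_{t_j})$, $0\le j\le m$. Then $A_+\cup(-A_-)$ is $M$, and its map to $X$ is homotopic to the projection of $g$. In particular $U$ vanishes on it.

\p{2.2. Gauss measures.} For a piece $A$, let $\gamma(A)$ be the image of its volume measure under the Gauss map. We view it on the compact space $\overline\G_\e$. The {\it barycenter} of a signed measure $\mu$ is $\int P\,d\mu(P)\in\Pi$. The class of a pair is the barycenter of $\gamma(A_+)-\gamma(A_-)$.

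Let $\M(v)$ be the weak closure of the set of all $(\gamma(A_+)/N,\gamma(A_-)/N)$, where $N\ge1$ and $(A_+,A_-)$ is an $\e$--pair of class $Nv$. Define $\M(0)$ in the same way. Disjoint unions show that $\M(0)$ is a closed convex cone and that $\M(v)+\M(0)\subset\M(v)$. Also, $\M(0)$ is stable under exchanging the two measures.

Write $[\xi]=|\xi|\,\delta_{\xi/|\xi|}$. For a segment lying in $\G_\e$ and $0\le s\le1$ we have
$$
\big((1-s)[\xi_0]+s[\xi_1],\ [\xi_s]\big)\in\M(0).
\eqno(2.1)
$$
Indeed, suppose that $S_1-S_0=l\otimes l$, and put $S_s=S_0+s\,l\otimes l$. Take for $A_-$ and $A_+$ the gradient graphs over the unit cube of
$$
\tfrac12S_sx\cdot x\qquad\text{and}\qquad \tfrac12S_sx\cdot x+k^{-2}\chi(x)\,h(k\,l\cdot x).
$$
Here $\chi$ is a cutoff equal to 1 on most of the cube. The function $h$ is periodic, $h''$ takes values in $[-s,1-s]$, and $h''$ is an endpoint of this interval on most of the period. The second Hessian is $S_s+\chi h''\,l\otimes l+O(1/k)$, and (2.1) follows in the limit.

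\p{2.2.1. Lemma.} {\it The measures $(1-s)[\xi_0]+s[\xi_1]-[\xi_s]$ span the space of finitely supported signed measures on $\G_\e$ with zero barycenter.}

{\bf Proof.} By duality, we must show that a function $\psi$ on $\G_\e$ which annihilates them is the restriction of a linear form on $\Pi$. Extend $\psi$ homogeneously of degree one. On a small box, $\psi(\xi(S))$ is affine in each coordinate, so it is a polynomial. This polynomial is affine in every direction of rank one.

Such a polynomial is a linear combination of minors (cf.~[BCO]). In fact, these polynomials form a representation of $GL_n$. A highest weight vector among polynomials in a symmetric matrix is a monomial in the leading principal minors ([GW], 5.7). If it is affine in $S_{11}$, it is a single minor or a constant.

Thus $\psi$ is locally a linear form. This form is unique, and $\G_\e$ is connected.

\p{2.2.2. Proposition.} {\it Let $\nu$ be a finitely supported positive measure on $\G_\e$ with barycenter $v$. Then there are $(\mu_+,\mu_-)\in\M(v)$, a number $c>0$, and a positive measure $\nu'$ with support $\overline\G_\e$, such that}
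$$
\mu_+\ \ge\ (1+c)\,\mu_-+\tfrac12\nu+\nu' .
\eqno(2.2)
$$

{\bf Proof.} Start with the pair of Proposition 2.1.1. Cover the supports of its measures by finitely many boxes in $\G_\e$. For $S$ in a box, apply (2.1) successively in all coordinate directions. This gives an element of $\M(0)$, continuous in $S$ and supported in the box, whose difference is a measure on the vertices minus $[\xi(S)]$. Integrate these elements and their transposes, and add them to our pair. We obtain $(\mu_+,\mu_-)\in\M(v)$ with $\mu_+-\mu_-$ finitely supported. By Lemma 2.2.1 we can arrange that $\mu_+-\mu_-=\nu$. Both measures are still compactly supported in $\G_\e$.

Fix an atom $P_0$ of $\nu$. Call a positive measure $\sigma$ {\it accessible} if there are $(\mu'_+,\mu'_-)\in\M(0)$ and $m\ge0$ with
$$
\mu'_++m\,\delta_{P_0}\ \ge\ 2\mu'_-+\sigma .
\eqno(2.3)
$$
Call $m$ plus the total mass of $\mu'_+$ and $\mu'_-$ the {\it cost}. Accessible measures form a convex cone containing $\delta_{P_0}$. Weak limits of accessible measures of bounded cost are accessible. If $[\xi_{1/2}]$ is accessible, so is $[\xi_1]$: multiply its inequality (2.3) by four and add twice the element (2.1) with $s=\frac12$.

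Every point of $\G_\e$ can be reached from $P_0$ by a chain of such short steps, and their number is bounded on compact sets. Hence all $\delta_P$ are accessible, at locally bounded cost. Therefore $\mu_-$ is accessible. So is $\sigma=\mu_-+\nu''$, where $\nu''$ is a sum of point masses at a dense sequence, with sufficiently small weights.

Add $c(\mu'_+,\mu'_-)$ for this $\sigma$ to $(\mu_+,\mu_-)$, with $c\le1$ and $cm\delta_{P_0}\le\nu/2$. We get
$$
\mu_++c\mu'_+\ \ge\ (1+c)\mu_-+2c\mu'_-+\tfrac12\nu+c\nu'',
$$
which implies (2.2) for the new element.

\p{2.3. Cancellation of the negative piece.} A {\it copy} in $A_+$ of an open subset of the extended piece $A_-$ is an orientation preserving embedding of it into the interior of $A_+$ which commutes with the immersions.

\p{2.3.1. Lemma.} {\it Let $(A_+,A_-)$ be an $\e$--pair. Suppose that $A_-$ is covered by finitely many closed cubes $D_j$ whose neighborhoods have pairwise disjoint copies in $A_+$. Then the class of the pair is represented by a closed $\e$--piece $L$ on which $U$ vanishes in cohomology. It contains the part of $A_+$ outside the copies.}

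{\bf Proof.} For $u\in U$, the two primitives differ near $D_j$ by an exact form. Changing the primitive on $A_+$, we may assume that they agree there.

We modify $A_+$ inside the copies until it contains a copy of a neighborhood of $\bigcup D_j$. By induction, it suffices to treat two compact sets $D',D''$ whose neighborhoods $O',O''$ have disjoint copies. Put $D=D'\cup D''$. Choose a smooth function $h$ with regular value 0 such that
$$
D\cap\{h\le0\}\subset O',\qquad D\cap\{h\ge0\}\subset O''.
$$
Let $W\subset O'\cap O''\cap\{h=0\}$ be a compact hypersurface with smooth boundary $Z$, containing $D\cap\{h=0\}$ in its interior. Cut $A_+$ along the two copies of $W$ and reglue crosswise. The side $h\le0$ of the first copy and the side $h\ge0$ of the second now contain a copy of a neighborhood of $D$. The primitives still match.

The new manifold is immersed except along $Z$. The normal bundle of $Z$ in $A_-$ is trivial. An orthonormal frame gives tubular coordinates $(\zeta,z)\in Z\times\C$, in which our manifold is the double covering $z=s^2$. Choose a Weinstein neighborhood modelled on $T^*Z\times T^*\C$, whose differential along the zero section identifies covectors with normal vectors by means of the metric and multiplication by $i$. Replace the double covering by
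$$
Z\times\operatorname{graph}\ d\big(\delta\,\chi(|z|)\operatorname{Re}z^{3/2}\big).
$$
Here $\chi$ equals 1 near zero and is supported so close to zero that $D$ is not affected.

Where $\chi=1$, the second factor is the smooth surface $s\mapsto(s^2,\frac32\delta\bar s)$. It is special Lagrangian of phase zero in $T^*\C$, because $\operatorname{Re}z^{3/2}$ is harmonic. Hence for $|z|\le r$ the phase of the new manifold is within $O(r+\delta)$ of the phase of $A_-$ at $\zeta$. For $|z|\ge r$ its tangent planes tend to those of $A_-$ as $\delta\to0$. Taking first $r$ and then $\delta$ small, we obtain an $\e$--piece. The modification is a homotopy supported away from $D$, so the primitives can be adjusted away from $D$.

Finally, remove from $A_+$ the interior of the copy of $A_-$, and glue the new boundary to $\partial A_+$. Near the seam we see the inner and the outer side of $\partial A_-$ in its extension. The result is the required $L$.

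\p{2.3.2. Proposition.} {\it Let $\nu=\sum w_Q\delta_Q$ be a finitely supported positive measure on $\G(0)$ with barycenter $v$. For every small $\e$ there is a closed $2\e$--piece $L$ of class $Nv$, $N>0$, on which $U$ vanishes in cohomology, and such that $\gamma(L)$ has mass at least $Nw_Q/4$ in the $\e$--neighborhood of each $Q$.}

{\bf Proof.} Take $(\mu_+,\mu_-)$ and $c$ from (2.2). Choose $\eta>0$ with $(1+\eta)^{n+1}\le1+c$, and then $\kappa$ much smaller than $\eta^2\e$. Choose finitely many disjoint non--empty open sets $E_i\subset\overline\G_\e$ of diameter less than $\kappa$, whose closures cover $\overline\G_\e$ and whose boundaries have measure zero for $\mu_\pm$. By (2.2) there is an $\e$--pair of class $Nv$ with
$$
\gamma(A_+)(E_i)>(1+c)\,\gamma(A_-)(\overline E_i)+N\nu(E_i)/3
\qquad\text{for all } i.
\eqno(2.4)
$$
Fix $P_i\in E_i$ with an orthonormal basis. A {\it cube of type $i$ and size $s$} in a piece is a part of it which is a graph over a coordinate cube of side $s$ in $P_i$.

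Let $s\to0$. The compact part of $A_-$ with tangent planes in $\overline E_i$ is covered by at most $s^{-n}(\gamma(A_-)(\overline E_i)+o(1))$ cubes of type $i$ and size $s$. The open part of $A_+$ with tangent planes in $E_i$ is filled, up to volume $o(1)$, by disjoint open cubes of type $i$ and size $(1+\eta)s$. Each of these has volume at most $(1+c)s^n$. By (2.4), we can assign to the cubes of $A_-$ distinct cubes of $A_+$ of the same type, leaving a volume at least $N\nu(E_i)/4$ unused.

Consider two corresponding cubes, and translate one so that their centers coincide. They are gradient graphs of functions $F_\pm$ which vanish at the center together with their gradients, and whose Hessians are $O(\kappa)$. Replace $F_+$ by $F_++\chi(F_--F_+)$, where $\chi$ is a cutoff equal to 1 on the cube of size $(1+\eta/2)s$. The new Hessian is $O(\kappa\eta^{-2})$, so the phase remains less than $2\e$ in absolute value. This is still true if the translation is replaced by a sufficiently close torsion point of $X$.

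Let $\Sigma\subset X$ be a finite subgroup containing all these translations. Replace the pair by the disjoint union of its translates by $\Sigma$, and $N$ by $N|\Sigma|$. Now each cube of $A_-$ has its own cube of $A_+$ in the right position. Perform all the replacements and apply Lemma 2.3.1 to the resulting $2\e$--pair.

\p{2.4. Chains of planes.} For $P,P'\in\G(0)$ write $P\to P'$ if, in suitable unitary coordinates and ignoring orientations,
$$
P=\R^n,\qquad P'=\operatorname{diag}(e^{i\phi_j})\,\R^n,\qquad 0<\phi_j<\pi,\quad \textstyle\sum\phi_j=\pi .
\eqno(2.5)
$$
For transversal planes of $\G(0)$ the sum of the angles is a multiple of $\pi$. Hence this relation is open. It is also $SU(n)$--invariant. The semigroup generated by a non--empty open subset of a compact connected group is the whole group. Thus any two planes of $\G(0)$ are joined by a chain of arrows.

By compactness, there are a finite set $\mathcal Q\subset\G(0)$, a number $k_0$, and a compact set $\mathcal K$ of pairs (2.5) with the following property. Any $P,P'\in\G(0)$ are joined by a chain
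$$
P\to Q_1\to\dots\to Q_k\to P',\qquad k\le k_0,\quad Q_j\in\mathcal Q,
\eqno(2.6)
$$
all of whose arrows lie in $\mathcal K$. Since $v$ is interior to $C_0$, we have $v-w\sum_{Q\in\mathcal Q}Q\in C_0$ for small $w>0$. So we can fix $\nu$ in Proposition 2.3.2, independently of $\e$, with $w_Q>0$ for all $Q\in\mathcal Q$.

From now on $C$ denotes constants which depend only on $v$ and these choices. Three small parameters will be chosen: first $\delta$, then $t$, and $\e$ last.

\p{2.5. The network.} Take $L$ from Proposition 2.3.2 and compose its immersion with multiplication by a large integer on $X$. This dilates $L$. We may therefore assume that each intrinsic ball of radius $1/\e$ is a gradient graph over the tangent plane at its center, of a function of size $\e$ in $C^{10}$.

Choose a maximal 3--separated set of points of $L$, and call them {\it centers}. To each center $c$ assign a plane $P_c\in\G(0)$ within $C\e$ of its tangent plane. Take $P_c=Q$ whenever the tangent plane is within $2\e$ of $Q\in\mathcal Q$. Before the dilation, the volume of $L$ was at most $2N\Omega(v)$. Hence each $Q\in\mathcal Q$ is assigned to a proportion at least $1/C$ of all centers. By a perturbation of size $C\e$, make $L$ affine and parallel to $P_c$ on the unit ball about each $c$.

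\p{2.5.1. The graph.} There are absolute constants $d_0,h_0>0$ such that any finite set is the vertex set of a graph of degree at most $d_0$ with the following expansion property (see [HLW]):
$$
\begin{array}{c}
\text{a set $S$ of at most half of the vertices is joined}\\
\text{to its complement by at least $h_0|S|$ edges.}
\end{array}
\eqno(2.7)
$$
Take such a graph on the set of centers. Replace each edge $\{c,c'\}$ by two directed paths, one from $c$ to $c'$ and one back, which follow chains (2.6). For the intermediate vertices take centers with $P_c=Q_j$, using the centers of each kind as evenly as possible.

The resulting directed multigraph has degrees at most $C$ and still satisfies (2.7). At each vertex, the numbers of incoming and outgoing edges are equal. For each edge from $c$ to $c'$, the pair $(P_c,P_{c'})$ lies in $\mathcal K$.

\p{2.5.2. Sites.} For each edge at $c$, choose a point, called a {\it site}, within distance $\frac12$ of $c$. We can keep all sites $25r_0$ apart, where $r_0<1/100$ is independent of $\e$.

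Near each site, shift $L$ parallel to itself by an arbitrarily small amount, by cutting off a linear function. In this way we make all sites map to torsion points of $X$, while $L$ stays affine within $8r_0$ of each site. Divide $X$ by its subgroup of $m$--torsion points, for a suitable $m$. Now all sites map to the origin. The quotient is homothetic to $X$, so it suffices to construct our special Lagrangian there. Its small size is irrelevant: all estimates below are made on the source, using local lifts of the immersion to $\C^n$.

\p{2.5.3. Necks.} Let $G$ be the fundamental solution of the Laplacian on $\R^n$, so that $\Delta G=\delta_0$. For an edge $e$ from $c$ to $c'$, let $N_e$ be the Lawlor neck with ends $P_c,P_{c'}$, normalized as in the Appendix. The ends of the dilated neck $tN_e$ are gradient graphs over $|x|\ge Ct$ of functions
$$
F_t=\pm t^nG+O(t^{n+2}|x|^{-n}),
$$
with the plus sign on $P_c$ and the minus sign on $P_{c'}$.

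Join the two sites of $e$ by $tN_e$. At each end, pass back to $L$ along the gradient graph of $\chi_1F_t$, where $\chi_1$ is a fixed radial cutoff, equal to 1 for $|x|\le5r_0$ and to 0 for $|x|\ge6r_0$. Doing this for all edges, we get a closed connected immersed Lagrangian $L_t$, homologous to $L$. Its map to the torus factors up to homotopy through $L$ with 1--cells attached. So $U$ still vanishes on it.

Let $\rho$ be a smooth function on $L_t$ which equals $|x|$ on the ends of the necks up to $7r_0$, is comparable to $t$ on their cores, and lies in $[7r_0,8r_0]$ elsewhere. The immersion has uniformly bounded geometry at the scale $\rho$. Outside the cores we identify $L_t$ with a subset of $L$. The two metrics differ there by $O((t/\rho)^{2n})$, together with their scaled derivatives.

For a function or form $f$, let $|f|_k(x)$ be its $C^{k,1/2}$ norm on the ball of radius $\rho(x)/C$ about $x$, where derivatives and difference quotients are multiplied by the corresponding powers of $\rho(x)$. For functions $f$ and 1--forms $a$ put
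$$
w=1+t^{1/2}\rho^{-n-1/2},\qquad
\|f\|=\sup w^{-1}|f|_0,\qquad \|a\|=\sup\rho^{n-1}|a|_1 .
$$
The integral of $w$ over each neck is at most $C$, and
$$
w/C\le\rho^{-n}\le(\rho/t)^{1/2}w .
\eqno(2.8)
$$

\p{2.6. The linear problem.} Fix a smooth cutoff $\chi$ equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Call a function $f$ {\it balanced} if $f=\sum_cf_c$, where $f_c$ is supported in the part $\rho\ge r_0$ of the ball of radius 4 about $c$ in $L$, has $C^{0,1/2}$ norm at most 1, and $|\int_Lf_c|\le t$.

\p{2.6.1. Lemma.} {\it For each $\delta>0$ there is $C_\delta$ such that the following holds for small $t$, and $\e$ small depending on $t$. For every balanced $f$ there is a closed 1--form $a$ on $L_t$, supported in $\rho\ge\sqrt t$, with}
$$
|a|_1\le C_\delta,\qquad \|\dv a-f\|\le\delta .
$$

{\bf Proof.} Let $R$ be large, and $t\le1/R$. On the ball of radius $3R$ about $c$, use projection to $P_c$ as a chart. As $\e\to0$, the metric of $L$ tends to the Euclidean one in these charts, uniformly in $c$. Put
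$$
\varphi_c=\chi(|x|/R)\,(G*f_c),\qquad \varphi=\textstyle\sum_c\varphi_c .
$$
The integral of $f_c$ is $O(1/R)$. Hence the derivatives of order $k$ of $G*f_c$ are $O(R^{1-n-k})$ for $R\le|x|\le2R$. Therefore $\Delta\varphi_c-f_c=O(R^{-n-1})$ in $C^{0,1/2}$, once $\e$ is small. Each point lies in the supports of $O(R^n)$ of the $\varphi_c$. Thus, on $L$,
$$
\|\Delta\varphi-f\|_{C^{0,1/2}}\le C/R,\qquad \|\varphi\|_{C^{2,1/2}}\le C_R .
$$
Near each site $p$ replace $\varphi$ by $\varphi(p)+(1-\chi(\rho/\sqrt t))(\varphi-\varphi(p))$. The differential of the new function vanishes for $\rho\le\sqrt t$. It extends by zero to a closed form $a$ on $L_t$, with $|a|_1\le C_R$.

On $\sqrt t\le\rho\le2\sqrt t$ we have $f=0$, $|\dv a|_0\le C_Rt^{-1/2}$, and $w\ge t^{-5/4}/C$ because $n\ge3$. Passing from the metric of $L$ to that of $L_t$ adds an error at most $C_Rt^{n-1/2}$. Altogether $\|\dv a-f\|\le C/R+C_Rt^{3/4}$. Choose first $R$ and then $t$.

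\p{2.6.2. Proposition.} {\it There is a constant $\Lambda$ such that the following holds for small $t$, and $\e$ small depending on $t$. For every $f\in C^{0,1/2}(L_t)$ with integral zero, there is a closed 1--form $a$ with $\dv a=f$ and $\|a\|\le\Lambda\|f\|$.}

{\bf Proof.} Let $\|f\|=1$. It suffices to find a closed $a$ with $\|a\|\le C$ and $\|\dv a-f\|\le\frac12$. The remainder again has integral zero, and we can sum a geometric series.

We begin with the necks. Their parts $\rho\le5r_0$ are parts of the complete manifolds $tN_e$. Using the Green function of $tN_e$, solve $\Delta\varphi_e=\chi(\rho/r_0)f$ there. By (A.2),
$$
|\varphi_e(x)|\le C\int_{\rho\le2r_0}d(x,y)^{2-n}w(y)\,dy\le C\rho(x)^{2-n}.
$$
Indeed, the region $d(x,y)\le\rho(x)/C$ contributes at most $C\rho(x)^2w(x)$, and the rest at most $C\rho(x)^{2-n}\int w$. Schauder estimates and (2.8) give $|d\varphi_e|_1\le C\rho^{1-n}$. Thus the form $a'=\sum_ed(\chi(\rho/2r_0)\varphi_e)$ has $\|a'\|\le C$. The function $f'=f-\dv a'$ is supported in $\rho\ge r_0$, is bounded by $C$ in $C^{0,1/2}$, and has integral zero.

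Write $f'=\sum f'_c$, using a uniformly smooth partition of unity subordinate to the balls of radius 4 about the centers. The numbers $m_c=\int_{L_t}f'_c$ are bounded by $C$, and their sum is zero. By (2.7), for any set $S$ of centers, $|\sum_{c\in S}m_c|$ is at most $C$ times the number of edges joining $S$ to its complement. The max--flow min--cut theorem therefore gives real numbers $\lambda_e$, $|\lambda_e|\le C$, such that
$$
\sum_{e\text{ out of }c}\lambda_e-\sum_{e\text{ into }c}\lambda_e=m_c .
$$

Take the harmonic function on $tN_e$ with unit flux given by (A.3). On each end, interpolate in the annulus $2r_0\le\rho\le4r_0$ between this function and its limit at infinity. The differential of the result extends by zero to a closed form $b_e$ on $L_t$, with $\|b_e\|\le C$. Its divergence is bounded by $C$ in $C^{0,1/2}$ and is supported in the two annuli. It has integral $1$ on the annulus at the source of $e$, and $-1$ on the other.

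Hence $f'-\sum\lambda_e\dv b_e$ is $C$ times a balanced function. Apply Lemma 2.6.1 to it with $\delta=1/2C$, and add $a'+\sum\lambda_eb_e$ to the resulting form.

\p{2.7. Proof of Theorem 1.3.1.} Apply Moser's method to the normal exponential map of $L_t$. This construction is local and commutes with dilations. It gives an immersed Weinstein neighborhood of width $\rho/C$, with uniform bounds at the scale $\rho$. Thus a closed form $a$ with $|a|_*:=\rho^{-1}|a|_1\le1/C$ defines a Lagrangian immersion $f_a$ homotopic to the given one. Write
$$
f_a^*\im\Omega=\Phi(a)\,\mathrm{vol}_{L_t},\qquad \Phi(a)=\sin\theta+\dv a+\mathcal N(a),
$$
where $\theta$ is the phase of $L_t$. The linearization of $\Phi$ at zero is $a\mapsto\dv(\cos\theta\,a)$ (see [Mc], [Jo1]). By Taylor's formula, $\mathcal N(0)=0$ and
$$
|\mathcal N(a)-\mathcal N(a')|_0\le C\,(|\theta|_1+|a|_*+|a'|_*)\,|a-a'|_* .
\eqno(2.9)
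$$
The integral of $\Phi(a)$ is zero, because $\im\Omega(v)=0$.

For $\e$ small depending on $t$, we have $|\theta|_1\le Ct^n$ and $\|\sin\theta-t^nf_0\|\le t^{n+1}$. Here $f_0$ equals $\pm\Delta(\chi_1G)$ on the annuli $5r_0\le\rho\le6r_0$ and vanishes elsewhere. Each annulus contributes $\mp1$ to its integral. Since every center has equally many incoming and outgoing edges, $f_0$ is $C$ times a balanced function. Lemma 2.6.1 gives a closed form $a_0$, supported in $\rho\ge\sqrt t$, with
$$
|a_0|_*\le C_\delta t^{n-1/2},\qquad \|\dv a_0+t^nf_0\|\le\delta t^n .
$$
By (2.9), $\|\mathcal N(a_0)\|\le C_\delta t^{2n-1}$. So $\|\Phi(a_0)\|\le2\delta t^n$ for small $t$.

Suppose that $a$ and $a'$ are within $4\Lambda\delta t^n$ of $a_0$ in the norm $\|\cdot\|$. Then
$$
|a|_*,\ |a'|_*\le C_\delta t^{n-1/2}+4\Lambda\delta\,(t/\rho)^n,\qquad
|a-a'|_*\le\rho^{-n}\|a-a'\| .
$$
Since $t/C\le\rho\le1$, the estimates (2.8) and (2.9) give
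$$
\|\mathcal N(a)-\mathcal N(a')\|\le C\,(C_\delta t^{n-1}+\Lambda\delta)\,\|a-a'\| .
$$
Choose $\delta$ and then $t$ so small that all these forms lie in the Weinstein neighborhood and the coefficient on the right is at most $1/2\Lambda$. Then choose $\e$. This order is legitimate because none of the constants depends on $\e$ or on the size of $L$.

Define $a_{k+1}=a_k+b_k$, where $b_k$ is the solution of $\dv b_k=-\Phi(a_k)$ given by Proposition 2.6.2. Then $\Phi(a_{k+1})=\mathcal N(a_{k+1})-\mathcal N(a_k)$. By induction,
$$
\|\Phi(a_k)\|\le2^{1-k}\delta t^n,\qquad \|b_k\|\le2^{1-k}\Lambda\delta t^n .
$$
The $a_k$ converge in $C^{1,1/2}$ to a closed form $a$ with $\Phi(a)=0$. The tangent planes of $f_a$ are close to those of $L_t$, so their phase is zero. Locally $f_a$ is the gradient graph of a $C^{2,1/2}$ solution of the special Lagrangian equation, which is elliptic and analytic. Hence it is real analytic in suitable charts. Since $f_a$ is homotopic to the immersion of $L_t$, it has the properties a) and b). The theorem is proved.

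\hd{Appendix. Lawlor necks}

For positive $a_1,\dots,a_n$ put
$$
p(y)=y^{-2}\Big(\prod_j(1+a_jy^2)-1\Big),\qquad
\psi_j(y)=\int_{-\infty}^y\frac{a_j\,dx}{(1+a_jx^2)\sqrt{p(x)}},
$$
$$
N=\Big\{\big(e^{i\psi_j(y)}\sqrt{a_j^{-1}+y^2}\ x_j\big)_j\ \Big|\ y\in\R,\ x\in S^{n-1}\Big\}\subset\C^n .
$$
Lawlor proved that $N$ is special Lagrangian and asymptotic to the planes (2.5) with $\phi_j=\psi_j(\infty)$. For a fixed value of $\prod a_j$, the correspondence $(a_j)\mapsto(\phi_j)$ is a homeomorphism onto the set of angles allowed in (2.5). See [Law] and [Ha], Ch.~7. Thus the necks for the pairs in $\mathcal K$ form a compact family, and the estimates below are uniform in it.

{\it Ends.} Put $c=(n\sqrt{a_1\cdots a_n})^{-1}$. Expanding the integrals, we get $\psi_j=c|y|^{-n}(1+O(y^{-2}))$ as $y\to-\infty$, and $\phi_j-\psi_j=cy^{-n}(1+O(y^{-2}))$ as $y\to+\infty$. We fix $\prod a_j$ so that $\nabla G=c|x|^{-n}x$. Then the ends are gradient graphs of functions
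$$
\pm G+O(|x|^{-n}),
\eqno(\mathrm A.1)
$$
with the plus sign over $P$ and the minus sign over $P'$. This expansion can be differentiated.

{\it The Green function.} The manifold $N$ is bi--Lipschitz equivalent to the connected sum of two copies of $\R^n$. Since $n\ge3$, it satisfies the Euclidean Sobolev inequality. This implies a Gaussian upper bound for the heat kernel ([SC], Ch.~4). Integrating in time, we get
$$
|G_N(x,y)|\le C\,d(x,y)^{2-n}
\eqno(\mathrm A.2)
$$
for the Green function. This bound is invariant under dilations.

{\it The flux.} Take a smooth function equal to 1 on the end $P$ and to 0 on the end $P'$, and subtract the Green potential of its Laplacian. The result is harmonic and has the same limits. Its flux through the neck equals its Dirichlet integral, which is bounded below in our compact family. After normalizing and dilating, we obtain a harmonic function $h$ on $tN$ whose gradient has outward flux 1 through the end $P$. If $h_\infty$ is its limit on an end, then by (A.2) and interior estimates
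$$
|h-h_\infty|\le C\rho^{2-n}\ \text{ on that end},\qquad |dh|_1\le C\rho^{1-n}\ \text{ on } tN .
\eqno(\mathrm A.3)
$$

\hd{References}

[BCO] J.~M.~Ball, J.~C.~Currie, P.~J.~Olver. {\it Null Lagrangians, weak continuity, and variational problems of arbitrary order.} J. Funct. Anal., 41 (1981), 135--174.

[BI] D.~Burago, S.~Ivanov. {\it Gaussian images of surfaces and ellipticity of surface area functionals.} Geom. Funct. Anal., 14 (2004), 469--490.

[BK] G.~Bredon, A.~Kosinski. {\it Vector fields on $\pi$--manifolds.} Ann. of Math., 84 (1966), 85--90.

[Bu] A.~Butscher. {\it Regularizing a singular special Lagrangian variety.} Comm. Anal. Geom., 12 (2004), 733--791.

[BW] J.~Block, S.~Weinberger. {\it Aperiodic tilings, positive scalar curvature, and amenability of spaces.} J. Amer. Math. Soc., 5 (1992), 907--918.

[Do] S.~Donaldson. {\it Deformations of multivalued harmonic functions.} Quart. J. Math., 72 (2021), 199--235.

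[EM] Y.~Eliashberg, N.~Mishachev. {\it Introduction to the $h$--principle.} AMS, 2002.

[Gr] M.~Gromov. {\it Partial differential relations.} Springer, 1986.

[GW] R.~Goodman, N.~Wallach. {\it Symmetry, representations, and invariants.} Springer, 2009.

[Ha] F.~R.~Harvey. {\it Spinors and calibrations.} Academic Press, 1990.

[He] S.~He. {\it The branched deformations of the special Lagrangian submanifolds.} Geom. Funct. Anal., 33 (2023).

[HL] R.~Harvey, H.~B.~Lawson. {\it Calibrated geometries.} Acta Math., 148 (1982), 47--157.

[HLW] S.~Hoory, N.~Linial, A.~Wigderson. {\it Expander graphs and their applications.} Bull. Amer. Math. Soc., 43 (2006), 439--561.

[Jo1] D.~Joyce. {\it Special Lagrangian submanifolds with isolated conical singularities III, IV.} Ann. Global Anal. Geom., 26 (2004), 1--58, 117--174.

[Jo2] D.~Joyce. {\it Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow.} EMS Surv. Math. Sci., 2 (2015), 1--62.

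[La] H.~B.~Lawson. {\it The stable homology of a flat torus.} Math. Scand., 36 (1975), 49--73.

[Law] G.~Lawlor. {\it The angle criterion.} Inv. Math., 95 (1989), 437--446.

[Le1] Y.-I.~Lee. {\it Embedded special Lagrangian submanifolds in Calabi--Yau manifolds.} Comm. Anal. Geom., 11 (2003), 391--423.

[Le2] D.~Lee. {\it Connected sums of special Lagrangian submanifolds.} Comm. Anal. Geom., 12 (2004), 553--579.

[LS] Y.~Lekili, N.~Sheridan. {\it Rigidity, flexibility, and a sign error.} Preprint arXiv:2610.30976.

[Ma] Yu.~I.~Manin. {\it Mirror symmetry and quantization of abelian varieties.} In: Moduli of Abelian Varieties, Progr. Math. 195, Birkh\"auser, 2001, 231--254.

[Mar] E.~Markman. {\it Secant sheaves and Weil classes on abelian varieties.} Preprint arXiv:2509.23403.

[Mc] R.~McLean. {\it Deformations of calibrated submanifolds.} Comm. Anal. Geom., 6 (1998), 705--747.

[Mi] J.~S.~Milne. {\it On the Hodge, Tate, and standard conjectures for abelian varieties.} Preprint arXiv:2612.32557.

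[OA] OpenAI. {\it Algebraicity of Weil classes on split abelian eightfolds.} Preprint, 2026 (withdrawn).

[SC] L.~Saloff-Coste. {\it Aspects of Sobolev--type inequalities.} Cambridge University Press, 2002.

[StYZ] A.~Strominger, S.-T.~Yau, E.~Zaslow. {\it Mirror symmetry is $T$--duality.} Nucl. Phys. B, 479 (1996), 243--259.

[SW] R.~Schoen, J.~Wolfson. {\it Minimizing area among Lagrangian surfaces: the mapping problem.} J. Diff. Geom., 58 (2001), 1--86.

[TY] R.~Thomas, S.-T.~Yau. {\it Special Lagrangians, stable bundles and mean curvature flow.} Comm. Anal. Geom., 10 (2002), 1075--1113.

[Vo] C.~Voisin. {\it A counterexample to the Hodge conjecture extended to K\"ahler varieties.} Int. Math. Res. Notices, 20 (2002), 1057--1075.

[Zh] I.~Zharkov. {\it Tropical abelian varieties, Weil classes and the Hodge conjecture.} Preprint arXiv:2002.02347.

\end{document}
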